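\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\DR}{\operatorname{DR}}
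\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}

\title[Vanishing cycles and quasi-homogeneity]
{Vanishing cycles and the quasi-homogeneity of singularities of acyclic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isolated singularities of an acyclic algebraic hypersurface in $\bC^n$ are quasi-homogeneous, for every $n$. More generally, we bound the failure of quasi-homogeneity in one fibre of a rational function by the number of vanishing cycles at the other fibres.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $f\colon X\to\bC$ be a non-constant regular function on a connected quasi-projective manifold of dimension $n\ge 2$. The main examples are the polynomials on $\bC^n$, and the meromorphic functions $p/q$ on a projective manifold, restricted to the complement of $\{q=0\}$.

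For meromorphic functions with isolated singularities, including those along the indeterminacy locus, Siersma and Tib\u ar \cite{ST} showed that the number of cycles which vanish at a value $b$ is a sum $\mu_b+\lambda_b$ of Milnor numbers and polar Milnor numbers. These are topological data. We show that the vanishing cycles at the values $b\ne a$ restrict the {\em analytic} type of the singularities of the fibre $F_a=f^{-1}(a)$.

The model for such a restriction is the theorem of Lin and Zaidenberg \cite{LZ}: an irreducible contractible algebraic curve in $\bC^2$ is given, in suitable polynomial coordinates, by a weighted homogeneous equation. Zaidenberg's {\em Quasihomogeneity Conjecture} \cite{Za1,Za2} predicts the same for a contractible hypersurface in $\bC^n$ which has an isolated singular point.

We prove the local form of this conjecture in all dimensions (Corollary \ref{c:main}): {\em if an algebraic hypersurface $Y\subset\bC^n$ satisfies $H_{n-1}(Y;\bQ)=0$, then every isolated singularity of $Y$ is quasi-homogeneous.} Only one Betti number is required to vanish. There is no condition on the type of the singular point, on the other singularities of $Y$, or on the behaviour at infinity. It follows that an isolated hypersurface singularity occurs on a contractible algebraic hypersurface in $\bC^n$ if and only if it is quasi-homogeneous. For general $X$, the hypothesis becomes $H_n(X,F_a;\bQ)=0$ (Theorem \ref{t:qh}). We do not construct the polynomial automorphism which the full conjecture asks for. Our global conclusion is weaker: if the equation $f$ of $Y$ has finitely many critical points, then $v(f)=f$ for some polynomial vector field $v$ (Corollary \ref{c:euler}).

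These results come from an inequality which holds for every $f$ (Theorem \ref{t:ineq}):
\[
\sum_{x}\Delta(f,x)\ \le\ \sum_{b\ne a}\nu_b\ \le\ b_n(X,F_a).
\]
Here $x$ runs over the isolated singular points of $F_a$, and $\nu_b$ is the number of vanishing cycles of middle dimension at $b$. The {\em defect} $\Delta(f,x)$ is a non-negative rational number, determined by the spectral numbers which are lost in passing from the Milnor algebra to the Tjurina algebra. The inequality cannot be improved by a factor greater than $4$ (Example \ref{ex:annulus}).

The key step is Proposition \ref{p:local}. It shows that the multiplication by $f$ on the Milnor algebra forces the Kodaira--Spencer map of the {\em global} family of fibres to vanish to an order at least equal to the defect. On the other hand, each vanishing cycle elsewhere accounts for at most one pole. When the defect is zero, the only remaining obstruction to quasi-homogeneity lies in the Jordan blocks of the local monodromy, which we treat in \S\ref{s:mon}. Applications to polynomials and pencils, and examples, are in \S\ref{s:ex}.

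The proofs of the Lin--Zaidenberg theorem use Teichm\"uller theory, knot theory or the theory of open surfaces; see \cite{AS,Pa2} for an account. The singularities of normal $\bQ$-acyclic surfaces are described in \cite{Pa1}, again by methods special to surfaces. We know of no published result of this kind in arbitrary dimension. Brieskorn lattices of tame polynomials were studied by Sabbah \cite{Sab}, and recent work on the topology of the fibres of polynomial and rational functions includes \cite{MM,Ta}. Our tools are M.~Saito's mixed Hodge modules, and the relation between multiplication by $f$ and monodromy due to Varchenko \cite{Va} and to Scherk and Steenbrink \cite{SS}. Counting zeros and poles of a Kodaira--Spencer map against the negativity of its kernel is the usual method for Arakelov inequalities \cite{Pe,Zu,GGK}. What is new here is the local estimate for the zeros, and its consequences.

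\section{The defect of quasi-homogeneity along a fibre}\label{s:defect}

For $S\subset\bC$ we write $F_S:=f^{-1}(S)$. There is a finite set $\Lambda\subset\bC$ outside of which $f$ is a locally trivial fibration. Unless otherwise stated, (co)homology has rational coefficients. We denote by $\Sigma_a$ the set of points of $F_a$ which are isolated points of $\Sing f$.

\begin{definition}
Let $D_b$ be a small closed disc centered at $b\in\bC$, and let $s_b\in\partial D_b$. The {\em number of vanishing cycles at $b$} is $\nu_b:=b_n(F_{D_b},F_{s_b})$.
\end{definition}

This number takes into account the cycles which vanish at infinity. It is zero for $b\notin\Lambda$. For meromorphic functions with isolated singularities in the sense of \cite{ST}, it equals $\mu_b+\lambda_b$.

Since $f$ is not proper, $F_{D_a}$ need not retract to $F_a$. One inequality nevertheless survives, by a standard argument with twisted coefficients.

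\begin{proposition}\label{p:betti}
For every $a\in\bC$ we have $\sum_{b\ne a}\nu_b\le b_n(X,F_a)$.
\end{proposition}

\begin{proof}
Let $a=0$, let $\iota\colon U=X\setminus F_0\to X$ be the inclusion, and let $\cL_\zeta$ be the pull-back to $U$ of the complex local system of rank one on $\bC^*$ with monodromy $\zeta$. It is trivial over the discs $D_b$ for $b\ne 0$. Join these discs to $D_0^*=D_0\setminus\{0\}$ by disjoint paths. By retraction and excision we get:
\[
H^n(U,F_{D_0^*};\cL_\zeta)\simeq\bigoplus_{b\ne0}H^n(F_{D_b},F_{s_b};\bC).
\]
By the Wang sequence, $H^*(F_{D_0^*};\cL_\zeta)=0$ for all but finitely many $\zeta$. The local Milnor fibrations at the points of $F_0$ have altogether finitely many monodromy eigenvalues, so their Wang sequences give $\iota_!\cL_\zeta=R\iota_*\cL_\zeta$ for all but finitely many $\zeta$. Hence
\[
\dim H^n(X,\iota_!\cL_\zeta)=\sum_{b\ne 0}\nu_b\quad\mbox{for general }\zeta.
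\]
Using a finite triangulation of a compactification of $(X,F_0)$, one computes $H^*(X,\iota_!\cL_\zeta)$ by a finite complex whose differentials are matrices of Laurent polynomials in $\zeta$. The dimension is therefore upper semicontinuous in $\zeta$. At $\zeta=1$ it equals $b_n(X,F_0)$.
\end{proof}

We now turn to the local invariants. Let $x\in\Sigma_a$ and assume, to simplify notation, that $a=0$. Let $J\subset\cO_{X,x}$ be the Jacobian ideal and $A_x=\cO_{X,x}/J$ the Milnor algebra. The Milnor and Tjurina numbers are $\mu_x=\dim A_x$ and $\tau_x=\dim A_x/fA_x$. The singularity is {\em quasi-homogeneous} if $f$ is a weighted homogeneous polynomial, with positive weights, in some local analytic coordinates at $x$. By K.~Saito's theorem \cite{SaK}, this is equivalent to $f\in J$, that is, to $\mu_x=\tau_x$.

The algebra $A_x$ carries a finite decreasing filtration by ideals $V^\beta A_x$, $\beta\in\bR$, induced from the Brieskorn lattice. Its jumps are the spectral numbers, normalized to lie in $(0,n)$. Let $T=T_sT_u$ be the monodromy on the cohomology $H^{n-1}(M_x)$ of the Milnor fibre, let $N_x=\log T_u$, and let $m_x$ be the order of $T_s$. We recall from \cite{Va} and \cite[\S7]{SS} that the jumps lie in $\frac1{m_x}\bZ$, that $fV^\beta A_x\subset V^{\beta+1}A_x$, and that
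\begin{equation}\label{eq:N}
\sum_\beta\rank\bigl(f\colon\Gr_V^\beta A_x\to\Gr_V^{\beta+1}A_x\bigr)=\rank N_x .
\end{equation}

\begin{definition}\label{d:defect}
The {\em defect} of $f$ at $x$ is the number
\[
\Delta(f,x):=\int_0^\infty d_x(\beta)\,d\beta,\qquad
d_x(\beta):=\dim\frac{fA_x\cap V^{\beta+1}A_x}{fV^\beta A_x}.
\]
For $x\in\Sigma_a$ with $a\ne0$, one replaces $f$ by $f-a$.
\end{definition}

\begin{lemma}\label{l:defect}
We have $0\le\mu_x-\tau_x-\rank N_x\le m_x\,\Delta(f,x)$. Moreover, $\Delta(f,x)=0$ if and only if $\mu_x-\tau_x=\rank N_x$.
\end{lemma}

\begin{proof}
The space $fA_x$ has dimension $\mu_x-\tau_x$. It carries the two filtrations $fA_x\cap V^\gamma A_x\supset fV^{\gamma-1}A_x$, indexed by $\gamma$. Choose a basis adapted to both, and let $\alpha_i\ge\alpha_i'$ be the orders of its elements for the first and for the second filtration. Then
\begin{equation}\label{eq:sum}
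\Delta(f,x)=\sum_i(\alpha_i-\alpha_i').
\end{equation}
The number of indices with $\alpha_i=\alpha_i'$ is the left hand side of (\ref{eq:N}). Every other index contributes at least $1/m_x$ to (\ref{eq:sum}).
\end{proof}

\begin{remark}
The $\alpha_i$ are the spectral numbers which do not belong to the Tjurina subspectrum of \cite{JKSY}. For the residue pairing, $V^\beta A_x$ is the orthogonal of $V^{>n-\beta}A_x$, see \cite[Ch.~10]{He}. This pairing puts $fA_x$ in duality with $A_x/\Ker f$, so the numbers $\alpha_i'-1$ are the $n-\alpha_i$, up to order. Hence
\[
\Delta(f,x)=\sum_{i=1}^{\mu_x-\tau_x}(2\alpha_i-n-1).
\]
For instance, the germ $u^4+v^5+u^2v^3$ has $\mu-\tau=1$, $\alpha_1=31/20$ and $\Delta=1/10$. We shall not need this formula.
\end{remark}

We can now state the two main theorems. In both of them, $f$ may have arbitrary singularities outside $\Sigma_a$ and at infinity.

\begin{theorem}\label{t:ineq}
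For every $a\in\bC$ we have:
\[
\sum_{x\in\Sigma_a}\Delta(f,x)\ \le\ \sum_{b\in\bC\setminus\{a\}}\nu_b\ \le\ b_n(X,F_a).
\]
\end{theorem}

\begin{theorem}\label{t:qh}
If $H_n(X,F_a;\bQ)=0$, then the singularity of $F_a$ at every point of $\Sigma_a$ is quasi-homogeneous.
\end{theorem}

The proofs are in \S\ref{s:hodge} and \S\ref{s:mon}, respectively. For $X=\bC^n$ we have $H_n(X,F_0)=H_{n-1}(F_0)$. Since the zero set of a weighted homogeneous polynomial is contractible, we get:

\begin{corollary}\label{c:main}
Let $Y=\{f=0\}\subset\bC^n$ be a reduced algebraic hypersurface.
\begin{enumerate}
\item[(a)] The sum of the defects at the isolated singular points of $Y$ is at most $b_{n-1}(Y)$.
\item[(b)] If $b_{n-1}(Y)=0$, for instance if $Y$ is contractible, then all the isolated singularities of $Y$ are quasi-homogeneous.
\end{enumerate}
In particular, an isolated hypersurface singularity is quasi-homogeneous if and only if it is isomorphic to a germ of a contractible algebraic hypersurface in an affine space. \qed
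\end{corollary}

\section{Zeros and poles of the Kodaira--Spencer map}\label{s:hodge}

Throughout this section $a=0$. We denote by $t$ the coordinate on $\bC$, and by $\sF_\bullet$ the increasing Hodge filtrations.

Choose a smooth variety $\bar X\supset X$ such that $P=\bar X\setminus X$ is a divisor and $f$ extends to a projective morphism $\bar X\to\bC$. The sheaf $\cO_{\bar X}(*P)$ underlies a mixed Hodge module. We index its Hodge filtration so that $\sF_{-1}=0$ and $\sF_k|_X=\cO_X$ for $k\ge0$. Its direct image by the graph embedding is
\[
\cB=\bigoplus_{i\ge0}\cO_{\bar X}(*P)\,\partial_t^i,\qquad
\sF_k\cB=\bigoplus_{i\ge 0}\sF_{k-i}\cO_{\bar X}(*P)\,\partial_t^i ,
\]
where $t$ and the vector fields $v$ on $\bar X$ act by:
\begin{equation}\label{eq:action}
t\cdot h\partial_t^i=fh\,\partial_t^i-ih\,\partial_t^{i-1},\qquad
v\cdot h\partial_t^i=v(h)\,\partial_t^i-v(f)h\,\partial_t^{i+1}.
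\end{equation}
Let $\DR\cB=\Omega^\bullet_{\bar X}\otimes\cB$ be the de Rham complex along $\bar X$, placed in degrees $-n,\dots,0$, with $\sF_k(\Omega^{n-j}\otimes\cB)=\Omega^{n-j}\otimes\sF_{k-j}\cB$. We put
\[
K:=R\Gamma(\bar X,\DR\cB),\qquad \cM:=H^0(K),\qquad G:=\Gr^{\sF}\cM .
\]
Then $G$ is a graded $\bC[t,\xi]$-module, where $\xi$ is the operator of degree $1$ induced by $\partial_t$. We write $\theta:=t\xi$.

For $b\in\bC$ and $z=t-b$, let $V^c_b$, $c\in\bR$, be the Kashiwara--Malgrange filtration along $z=0$. It is decreasing and left continuous, and $\partial_zz-c$ is nilpotent on $\Gr^c_{V_b}$. We abbreviate $V^c_0$ to $V^c$. The following facts from M.~Saito's theory will be used.

\begin{enumerate}
\item[(S1)] $(\cM,\sF)$ underlies, up to a shift of the filtration, a mixed Hodge module on $\bC$ with perverse sheaf ${}^p\cH^0(Rf_*\bQ_X[n])$. Outside $\Lambda$ it is an admissible, graded polarizable variation of mixed Hodge structure with fibres $H^{n-1}(F_s)$. See \cite[Theorem 3.27 and \S4]{Sa2}.
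\item[(S2)] For $c>0$, the map $z\colon\sF_kV_b^c\cM\to\sF_kV_b^{c+1}\cM$ is bijective. See \cite[3.2.1]{Sa1}.
\item[(S3)] The direct image is bistrict. That is, for all $i,k,c$, the group $H^i(\sF_kV^cK)$ maps isomorphically onto $\sF_kH^i(K)\cap V^cH^i(K)$. Here $\sF$ and $V$ on $H^i(K)$ are its Hodge and Kashiwara--Malgrange filtrations. See \cite[3.3.17]{Sa1}, \cite[2.14]{Sa2}, \cite[Proposition 3.2]{BMS}.
\end{enumerate}

The vanishing cycle functor commutes with perverse cohomology. By (S1), the vanishing cycle space of $\cM$ at $b$ therefore has the dimension of $H^n(F_{D_b},F_{s_b})$. In terms of the filtration $V_b$, this reads:
\begin{equation}\label{eq:nu}
\dim V_b^{c-1}\cM/V_b^c\cM=\nu_b\qquad\mbox{for }c\le 1 .
\end{equation}

We first locate the Milnor algebras inside $G$. Put $V^cG:=\Gr^{\sF}V^c\cM\subset G$. For $x\in\Sigma_0$, let $\theta$ act on $A_x[\xi]$ as multiplication by $f\xi$, and put
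\[
V^c(A_x[\xi]):=\bigoplus_{k\ge0}V^{c+k}A_x\cdot\xi^k .
\]
These subspaces of $G$ and of $A_x[\xi]$ are stable under $\theta$.

\begin{lemma}\label{l:split}
There is a linear map $\pi\colon G\to\bigoplus_{x\in\Sigma_0}A_x[\xi]$, commuting with $\theta$, with the following property. For $0<c\le1$ it preserves $V^c$, and the induced map
\[
G/V^cG\longrightarrow\bigoplus_{x\in\Sigma_0}A_x[\xi]/V^c(A_x[\xi])
\]
has a right inverse which commutes with $\theta$.
\end{lemma}

\begin{proof}
Trivialize $\Omega^n_X$ near each $x\in\Sigma_0$. By (\ref{eq:action}), we have $\Gr^{\sF}\cB=\cO_X[\xi]$ on $X$. There $t$ acts as $f$, and the differential of $\Gr^{\sF}\DR\cB$ is $\xi\,df\wedge$, up to sign. So
\[
\cH^0(\Gr^{\sF}\DR\cB)_x=\cO_{X,x}\oplus\bigoplus_{k\ge1}A_x\,\xi^k ,
\]
and this $\bC[t,\xi]$-module maps onto $A_x[\xi]$. By strictness, $G=H^0(\bar X,\Gr^{\sF}\DR\cB)$. We define $\pi$ by restricting to the stalks at the points of $\Sigma_0$.

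Fix $c\in(0,1]$ and let $Q:=\Gr^{\sF}\DR(\cB/V^c\cB)$. We have the exact sequence of complexes:
\[
0\to\Gr^{\sF}\DR V^c\cB\to\Gr^{\sF}\DR\cB\to Q\to0 .
\]
By (S3), the first arrow induces in hypercohomology the inclusions $\Gr^{\sF}V^cH^i(K)\subset\Gr^{\sF}H^i(K)$, for all $i$. Hence $H^0(\bar X,Q)=G/V^cG$.

We have $V^c\cB=\cB$ at the points where $f\ne0$. Since $c\le1$, the same holds at the points of $F_0$ where $df\ne0$. Thus no point of $\Sigma_0$ is a limit of other points of the support of $\cB/V^c\cB$. This sheaf is therefore the direct sum of its stalks at the points of $\Sigma_0$ and of a sheaf whose support is disjoint from $\Sigma_0$. A decomposition by supports is respected by $\sF$, by the de Rham differential and by $t\partial_t$. It follows that the restriction
\[
H^0(\bar X,Q)\longrightarrow\bigoplus_{x\in\Sigma_0}\cH^0(Q)_x
\]
has a right inverse which commutes with $\theta$.

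It remains to identify $\cH^0(Q)_x$. For $k\ge0$ we have $\Gr_k^{\sF}(\cB/V^c\cB)_x=\cO_{X,x}/\widetilde V^{c+k}$, where $\widetilde V^{c+k}$ is the ideal of those $h$ for which some element $h\partial_t^k+h_{k-1}\partial_t^{k-1}+\dots+h_0$ lies in $V^c\cB_x$. These ideals form the microlocal $V$-filtration of \cite{Sa3}. It is decreasing, and by \cite[Proposition 1.4]{JKSY} the image of $\widetilde V^\beta$ in $A_x$ is $V^\beta A_x$. So, for $k\ge1$, the part of degree $k$ of $\cH^0(Q)_x$ is
\[
\cO_{X,x}/(J+\widetilde V^{c+k})=A_x/V^{c+k}A_x .
\]
The same holds for $k=0$, because $J\subset\widetilde V^c$. Indeed, $1\in V^\varepsilon\cB_x$ for some $\varepsilon\in(0,1]$. Then $v(f)\partial_t=-v\cdot1\in V^\varepsilon\cB_x$ for every vector field $v$, which gives $J\subset\widetilde V^{1+\varepsilon}$.
\end{proof}

\begin{proposition}\label{p:local}
For $0<c\le1$ we have:
\[
\dim\frac{\theta G\cap V^cG}{\theta V^cG}\ \ge\ \sum_{x\in\Sigma_0}\ \sum_{k\ge0}d_x(c+k).
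\]
\end{proposition}

\begin{proof}
Let $W$ be a vector space with an endomorphism $\theta$ and a stable subspace $W'$. The map $w\mapsto\theta w$ induces an isomorphism
\[
\operatorname{Coker}\bigl(\Ker\theta|_W\to\Ker\theta|_{W/W'}\bigr)\ \simeq\ (\theta W\cap W')/\theta W' ,
\]
which is functorial in the pair $(W,W')$. We apply it to $\pi$. By Lemma \ref{l:split}, $\pi$ induces a surjection between the kernels of $\theta$ on the quotients by $V^c$. So $(\theta G\cap V^cG)/\theta V^cG$ maps onto the corresponding space for $\bigoplus_xA_x[\xi]$, which is
\[
\bigoplus_{x\in\Sigma_0}\ \bigoplus_{k\ge0}\ \frac{fA_x\cap V^{c+k+1}A_x}{fV^{c+k}A_x}\ \xi^{k+1}. \qedhere
\]
\end{proof}

We now pass to the generic point of $\bP^1$. Let $H:=\cM\otimes_{\bC[t]}\bC(t)$ and $E:=\Gr^{\sF}H=G\otimes_{\bC[t]}\bC(t)$. These are vector spaces of finite dimension over $\bC(t)$. The linear map $\xi\colon E\to E$ is the Kodaira--Spencer map of the variation in (S1), evaluated on $\partial_t$. We put
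\[
I:=\xi E=\theta E,\qquad \rho:=\dim_{\bC(t)}I .
\]

For $b\in\bP^1$, let $z$ be $t-b$ if $b\ne\infty$, and $1/t$ if $b=\infty$. Let $H^c_b\subset H$ be Deligne's lattice over the local ring $\cO_{\bP^1,b}$, on which the residue of $z\partial_z$ has its eigenvalues in $[c-1,c)$. We give it the filtration $H^c_b\cap\sF_\bullet H$, and obtain lattices
\[
L^c_b:=\Gr^{\sF}H^c_b\subset E,\qquad L_b^{c+1}=zL^c_b .
\]

\begin{lemma}\label{l:lattice}
For $b\in\bC$ and $c>0$, the localization at $b$ of $\Gr^{\sF}V^c_b\cM$ maps isomorphically onto $L^c_b$.
\end{lemma}

\begin{proof}
We localize all modules at $b$. Since $c>0$, multiplication by $z$ is injective on $V^c_b\cM$, and this module is identified with $H^c_b$. Let $h\in V^c_b\cM$ have its image in $\sF_kH$. For large $j$ we get $z^jh\in\sF_kV_b^{c+j}\cM$, which equals $z^j\sF_kV^c_b\cM$ by (S2). So $h\in\sF_kV^c_b\cM$, and the two filtrations agree.
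\end{proof}

For two lattices $L,L'$ in the same space, we use the index
\[
[L:L']:=\dim L/(L\cap L')-\dim L'/(L\cap L').
\]

\begin{definition}
The {\em order of the Kodaira--Spencer map} at $b\in\bP^1$ is
\[
e_b:=\int_0^1\,[\,I\cap L^c_b:\xi L^c_b\,]\,dc .
\]
\end{definition}

\begin{proposition}\label{p:degree}
We have $e_b=0$ for all but finitely many $b$, and $\sum_{b\in\bP^1}e_b\le0$.
\end{proposition}

\begin{proof}
Take a finite map $\varpi\colon C\to\bP^1$ from a smooth connected projective curve, such that the pull-back of our variation has unipotent local monodromies. Let $\bar\cH$ be its canonical extension to $C$, and $\cE:=\Gr^{\sF}\bar\cH$. The residues are nilpotent, so $\deg\cE=\deg\bar\cH=0$. Let $\cK,\cI\subset\cE$ be the subbundles which are generically the kernel and the image of $\xi$. Then $\xi$ defines a non-zero rational map of line bundles
\[
\det\xi\colon\det(\cE/\cK)\dashrightarrow\det\cI .
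\]

Let $y\in C$ lie over $b$, with ramification index $m$. We claim that $\det\xi$ has order $m\,e_b$ at $y$. We work over the completed local rings, with $z=w^m$. Call {\em chain} a decreasing, left continuous family of lattices $L^c$, with jumps in $\frac1m\bZ$ and with $L^{c+1}=zL^c$. A chain has an adapted basis $(u_i)$ with exponents $\gamma_i\in\frac1m\bZ$, meaning that
\[
L^c=\bigoplus_i z^{\lceil c-\gamma_i\rceil}\,\bC[[z]]\,u_i .
\]
One may choose this basis compatible with a given flag of subspaces, or adapted to a second chain as well. These are the standard properties of norms over a complete discretely valued field, see \cite[\S1]{BE}.

To a chain we associate the $\bC[[w]]$-lattice $L^\sharp$ generated by all the $w^{m(1-c)}L^c$ with $c\in\frac1m\bZ$. It has the basis $w^{m(1-\gamma_i)}u_i$. Its formation therefore commutes with taking induced chains on subspaces and on quotients. For the chain $H^c_b$, the operator $w\partial_w$ acts on $w^{m(1-c)}H^c_b$ through $m(\partial_zz-c)$. It thus preserves $H_b^\sharp$ and has nilpotent residue, so $H_b^\sharp$ is the completed stalk of $\bar\cH$ at $y$. Consequently, the completed stalks of $\cE$, of $\cI$ and of $\xi(\cE/\cK)$ are associated to the chains $L^c_b$, $I\cap L^c_b$ and $\xi L^c_b$.

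Take a basis adapted to the last two chains, with exponents $\gamma_i$ and $\gamma_i'$ respectively. The order of $\det\xi$ at $y$ is $m\sum_i(\gamma_i-\gamma'_i)$, whereas
\[
e_b=\sum_i\int_0^1\bigl(\lceil c-\gamma_i'\rceil-\lceil c-\gamma_i\rceil\bigr)\,dc=\sum_i(\gamma_i-\gamma_i').
\]
This proves the claim. Summing over $y$, we obtain:
\[
\deg\varpi\cdot\sum_be_b=\deg\cI-\deg(\cE/\cK)=\deg\cI+\deg\cK .
\]

We finally show that these two degrees are at most $0$. By admissibility \cite{SZ,Ka}, the weight filtration induces a filtration of $\cE$ by subbundles which are stable under $\xi$. Its graded pieces are the logarithmic Higgs bundles of polarizable variations of pure Hodge structure with unipotent local monodromies. By Simpson's theorem \cite{Si}, such a Higgs bundle is polystable of degree $0$. In particular, any subsheaf of the kernel of its Higgs field has degree at most $0$; see also \cite{Zu}. The graded pieces of the induced filtration on $\cK$ are such subsheaves, so $\deg\cK\le0$.

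The annihilator $\cI^\perp\subset\cE^\vee$ is the kernel of the Higgs field of the dual variation. The same argument gives $\deg\cI^\perp\le0$, and $\deg\cI^\perp=-\deg(\cE/\cI)=\deg\cI$.
\end{proof}

\subsection{Proof of Theorem \ref{t:ineq}}
The second inequality is Proposition \ref{p:betti}. For the first one, we bound each $e_b$ from below. Let $0<c\le1$.

{\em At $b=0$.} We have $\theta L^c_0\subset I\cap L^c_0$ and $\xi L^c_0=t^{-1}\theta L^c_0$. Hence
\[
[\,I\cap L^c_0:\xi L^c_0\,]=\dim\,(I\cap L^c_0)/\theta L^c_0\ -\ \rho .
\]
The module $(\theta G\cap V^cG)/\theta V^cG$ is a subquotient of $G/V^cG$. It is thus supported at $t=0$, and is unchanged by localization at $0$. By Lemma \ref{l:lattice}, it embeds into $(I\cap L^c_0)/\theta L^c_0$. We apply Proposition \ref{p:local} and integrate over $c$. Since $\sum_{k\ge0}\int_0^1d_x(c+k)\,dc=\Delta(f,x)$, we get:
\begin{equation}\label{eq:e0}
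e_0\ \ge\ \sum_{x\in\Sigma_0}\Delta(f,x)-\rho .
\end{equation}

{\em At $b=\infty$.} The operator $t\partial_t=-z\partial_z$ preserves $H^c_\infty$, so $\theta$ preserves $L^c_\infty$. Since $\xi=z\theta$, we have $\xi L^c_\infty\subset z(I\cap L^c_\infty)$, and therefore:
\begin{equation}\label{eq:einf}
e_\infty\ \ge\ \rho .
\end{equation}

{\em At $b\in\bC^*$.} We have $\partial_tV^c_b\cM\subset V_b^{c-1}\cM$. By Lemma \ref{l:lattice}, the lattice $L^c_b+\xi L^c_b$ is then contained in the image in $E$ of the localization of $\Gr^{\sF}V_b^{c-1}\cM$. By (\ref{eq:nu}), the codimension of $L^c_b$ in this image is at most $\nu_b$. So
\[
[\,I\cap L^c_b:\xi L^c_b\,]\ \ge\ -\dim\xi L^c_b/(\xi L^c_b\cap L^c_b)\ \ge\ -\nu_b ,
\]
which gives:
\begin{equation}\label{eq:eb}
e_b\ \ge\ -\nu_b .
\end{equation}

We add up (\ref{eq:e0}), (\ref{eq:einf}) and (\ref{eq:eb}). The rank $\rho$ cancels, and Proposition \ref{p:degree} yields
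\[
\sum_{x\in\Sigma_0}\Delta(f,x)-\sum_{b\in\bC^*}\nu_b\ \le\ \sum_{b\in\bP^1}e_b\ \le\ 0 .
\]
This completes the proof. \qed

\section{Polynomials, pencils and examples}\label{s:ex}

Let $f=p/q$ have isolated singularities in the sense of \cite{ST}. Theorem \ref{t:ineq} then becomes an inequality between local invariants at different fibres:
\[
\sum_{x\in\Sigma_a}\Delta(f,x)\ \le\ \sum_{b\ne a}(\mu_b+\lambda_b).
\]
So a singular point of positive defect forces either a critical point on another fibre, or vanishing cycles at the indeterminacy locus on another fibre.

For polynomials we have the following global form of K.~Saito's criterion. For irreducible curves it is a consequence of the Lin--Zaidenberg theorem, cf.\ \cite[\S6]{AS}.

\begin{corollary}\label{c:euler}
Let $f\in\bC[z_1,\dots,z_n]$ have finitely many critical points, and let $b_{n-1}(F_0)=0$. Then $f$ belongs to the ideal generated by its partial derivatives. This applies in particular to any tame polynomial whose only critical value is $0$.
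\end{corollary}

\begin{proof}
By Proposition \ref{p:betti}, $\nu_b=0$ for $b\ne0$, so $V^1_b\cM=\cM$ by (\ref{eq:nu}). Lemma \ref{l:split}, applied to $f-b$, shows that $\Sigma_b$ is empty. Thus all the critical points lie in $\Sigma_0$. By Theorem \ref{t:qh}, $f$ belongs to its Jacobian ideal locally at every point of $\bC^n$, hence globally. For a tame polynomial, $b_{n-1}(F_0)$ is the sum of the Milnor numbers of the critical points outside $F_0$, by \cite{Br}.
\end{proof}

\begin{corollary}\label{c:pencil}
Consider a pencil of hypersurfaces without fixed components on a projective manifold, with at most two singular members. Then every isolated singular point of a member which lies outside the base locus is quasi-homogeneous.
\end{corollary}

\begin{proof}
We may assume that the members over $\bC^*$ are smooth, and that the given point is on the member over $0$. The total space of the pencil is smooth over $\bC^*$ and outside the base locus. Resolve it without changing its smooth part, and let $X$ be the inverse image of $\bC$. We get a proper map $f\colon X\to\bC$ with $0$ as its only critical value. Then $F_0\subset X$ is a homotopy equivalence, and Theorem \ref{t:qh} applies.
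\end{proof}

\begin{example}\label{ex:annulus}
Let $k\ge1$, $p=2k+1$, $q=2k+3$, and consider on $\bC^2$:
\[
f=u^p+v^q+(uv)^{k+1}.
\]
The monomials $u^p/(uv)^{k+1}$ and $v^q/(uv)^{k+1}$ are coordinates on $(\bC^*)^2$, since $k(k+2)-(k+1)^2=-1$. So $F_0\setminus\{0\}$ is $\bP^1$ minus three points. For the weights $1/p$, $1/q$, the monomial $(uv)^{k+1}$ has degree $1+1/pq$. The germ at the origin is therefore irreducible, with $\mu=(p-1)(q-1)$ and with monodromy of order $pq$. It follows that $F_0$ is homeomorphic to $\bC^*$, and $b_1(F_0)=1$.

The linear span of $f$, $uf_u$, $vf_v$ contains the three monomials of $f$. Hence $\tau\le pq-k(k+2)$, and $\mu-\tau\ge k^2-2k-3$. By Lemma \ref{l:defect},
\[
\Delta(f,0)\ \ge\ \frac{k^2-2k-3}{(2k+1)(2k+3)},
\]
and the right hand side tends to $1/4$ as $k\to\infty$.

Thus Corollary \ref{c:main}(b) already fails for $b_{n-1}=1$, and $\mu-\tau$ is not bounded in terms of $b_{n-1}$ alone. Moreover, an inequality $\sum_x\Delta(f,x)\le C\cdot b_n(X,F_a)$ valid for all $f$ must have $C\ge1/4$. We do not know the best constant.
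\end{example}

\begin{example}
The surface $\{u(u-1)w=v^2\}\subset\bC^3$ is contractible, since the action with weights $(0,1,2)$ retracts it to the $u$-axis. It has two nodes. So the local actions with positive weights given by Corollary \ref{c:main} need not come from a global action with positive weights.
\end{example}

\begin{remark}
The other hypotheses of Corollary \ref{c:main}(b) are needed too.
\begin{enumerate}
\item[(a)] {\em Algebraicity.} Every isolated hypersurface singularity has a contractible representative in its Milnor ball.
\item[(b)] {\em The ambient space.} Let $R\subset\bC\{s\}$ be the local ring of any irreducible plane curve germ. Then $R\cap\bC[s]$ defines an abstract affine curve which is homeomorphic to $\bC$ and has this singularity.
\item[(c)] {\em Isolatedness.} The cone in $\bC^3$ over a projective plane curve is contractible, and its transversal singularities can be arbitrary reduced plane curve singularities.
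\end{enumerate}
\end{remark}

\section{Local monodromy when no other cycles vanish}\label{s:mon}

The vanishing of the defect does not by itself imply quasi-homogeneity. The cusps $T_{p,q,r}$ have $\mu-\tau=\rank N=1$, hence $\Delta=0$. We exclude such singularities by comparing the local and the global weight filtrations $W_\bullet$.

\begin{proposition}\label{p:weights}
Assume that $\nu_b=0$ for all $b\ne a$. Then
\[
\sum_{x\in\Sigma_a}(\mu_x-\tau_x)\ =\ \sum_{x\in\Sigma_a}\rank N_x\ \le\ \dim W_{n-3}H^{n-1}(F_a).
\]
\end{proposition}

\begin{proof}
The equality follows from Theorem \ref{t:ineq} and Lemma \ref{l:defect}. For the inequality, let $a=0$, and let $F$ be a general fibre close to $F_0$.

The perverse sheaf in (S1) has no vanishing cycles on $\bC^*$, so it is a shifted local system there. The monodromy group of $H^{n-1}(F)$ is therefore generated by the monodromy $T$ around $0$. Since $F$ is smooth, $W_{n-1}H^{n-1}(F)$ is the fibre of a polarizable variation of pure Hodge structure. By Deligne's semisimplicity theorem \cite{De}, $T$ is semisimple on it.

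Let $x\in\Sigma_0$, and let $M_x\subset F$ be the open Milnor fibre. The natural map $H_c^{n-1}(M_x)\to H^{n-1}(M_x)$ factors as
\[
H_c^{n-1}(M_x)\to H_c^{n-1}(F)\to W_{n-1}H^{n-1}(F)\to H^{n-1}(M_x),
\]
because $H_c^{n-1}(F)$ has weights at most $n-1$. The last arrow commutes with the monodromy. The image of the composition contains $\im(T-\mathrm{id})$, since the local geometric monodromy can be taken with compact support. So $T$ is semisimple on $\im(T-\mathrm{id})\subset H^{n-1}(M_x)$. This means that the Jordan blocks of $T$ on $H^{n-1}(M_x)$ have size $1$, except for $\rank N_x$ blocks of size $2$ with eigenvalue $1$.

We now use Steenbrink's mixed Hodge structure on the Milnor fibre \cite{St1,St2}. Its weight filtration is the monodromy filtration, centered at $n$ for the eigenvalue $1$, and at $n-1$ for the other eigenvalues. So $H^{n-1}(M_x)$ has only the weights $n-1$, $n$ and $n+1$, and the last one has multiplicity $\rank N_x$. By Poincar\'e duality, $W_{n-3}H_c^{n-1}(M_x)$ has dimension $\rank N_x$. This subspace maps to zero in $H^{n-1}(M_x)$, for reasons of weight. The exact sequence of mixed Hodge structures
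\[
0\to H^{n-1}_{\{x\}}(F_0)\to H_c^{n-1}(M_x)\to H^{n-1}(M_x)
\]
then gives $\dim W_{n-3}H^{n-1}_{\{x\}}(F_0)=\rank N_x$.

Consider finally the exact sequence
\[
H^{n-2}(F_0\setminus\Sigma_0)\to\bigoplus_{x\in\Sigma_0}H^{n-1}_{\{x\}}(F_0)\to H^{n-1}(F_0).
\]
The set $(F_0\setminus\Sing f)\cup\Sigma_0$ is Zariski open in $F_0$. By excision, the first arrow factors through $H^{n-2}(F_0\setminus\Sing f)$. This is the cohomology of a smooth variety, so its weights are at least $n-2$. Morphisms of mixed Hodge structures being strict, the second arrow is injective on $W_{n-3}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:qh}}
By Proposition \ref{p:betti}, the hypothesis gives $\nu_b=0$ for all $b\ne a$. It also implies that the restriction $H^{n-1}(X)\to H^{n-1}(F_a)$ is surjective. Since $X$ is smooth, the weights of $H^{n-1}(F_a)$ are then at least $n-1$. By Proposition \ref{p:weights}, $\mu_x=\tau_x$ for every $x\in\Sigma_a$, and we conclude by K.~Saito's theorem. \qed

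\begin{thebibliography}{JKSY}

\bibitem[AS]{AS} A. Assi, A. Sathaye, {\em On quasihomogeneous curves}, arXiv:math/0507136.

\bibitem[BE]{BE} S. Boucksom, D. Eriksson, {\em Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021), 107501.

\bibitem[Br]{Br} S.A. Broughton, {\em Milnor numbers and the topology of polynomial hypersurfaces}, Invent. Math. 92 (1988), 217--241.

\bibitem[BMS]{BMS} N. Budur, M. Musta\c t\u a, M. Saito, {\em Bernstein--Sato polynomials of arbitrary varieties}, Compos. Math. 142 (2006), 779--797.

\bibitem[De]{De} P. Deligne, {\em Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971), 5--57, and 44 (1974), 5--77.

\bibitem[GGK]{GGK} M. Green, P. Griffiths, M. Kerr, {\em Some enumerative global properties of variations of Hodge structures}, Mosc. Math. J. 9 (2009), 469--530.

\bibitem[He]{He} C. Hertling, {\em Frobenius manifolds and moduli spaces for singularities}, Cambridge Tracts in Math. 151, 2002.

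\bibitem[JKSY]{JKSY} S.-J. Jung, I.-K. Kim, M. Saito, Y. Yoon, {\em Hodge ideals and spectrum of isolated hypersurface singularities}, Ann. Inst. Fourier 72 (2022), 465--510; arXiv:1904.02453.

\bibitem[Ka]{Ka} M. Kashiwara, {\em A study of variation of mixed Hodge structure}, Publ. RIMS 22 (1986), 991--1024.

\bibitem[LZ]{LZ} V.Ya. Lin, M.G. Zaidenberg, {\em An irreducible simply connected algebraic curve in $\bC^2$ is equivalent to a quasihomogeneous curve}, Dokl. Akad. Nauk SSSR 271 (1983), 1048--1052.

\bibitem[MM]{MM} L. Maxim, J. Messina, {\em On the topology of fibers of complex polynomial maps}, arXiv:2608.04320.

\bibitem[Pa1]{Pa1} K. Palka, {\em Classification of singular $\bQ$-homology planes. I. Structure and singularities}, Israel J. Math. 195 (2013), 37--69.

\bibitem[Pa2]{Pa2} K. Palka, {\em A new proof of the theorems of Lin--Zaidenberg and Abhyankar--Moh--Suzuki}, arXiv:1405.5391.

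\bibitem[Pe]{Pe} C. Peters, {\em Arakelov-type inequalities for Hodge bundles}, arXiv:math/0007102.

\bibitem[Sab]{Sab} C. Sabbah, {\em Hypergeometric periods for a tame polynomial}, Port. Math. 63 (2006), 173--226.

\bibitem[SaK]{SaK} K. Saito, {\em Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen}, Invent. Math. 14 (1971), 123--142.

\bibitem[Sa1]{Sa1} M. Saito, {\em Modules de Hodge polarisables}, Publ. RIMS 24 (1988), 849--995.

\bibitem[Sa2]{Sa2} M. Saito, {\em Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.

\bibitem[Sa3]{Sa3} M. Saito, {\em On microlocal $b$-function}, Bull. Soc. Math. France 122 (1994), 163--184.

\bibitem[SS]{SS} J. Scherk, J.H.M. Steenbrink, {\em On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann. 271 (1985), 641--665.

\bibitem[ST]{ST} D. Siersma, M. Tib\u ar, {\em On the vanishing cycles of a meromorphic function on the complement of its poles}, in: Real and complex singularities, Contemp. Math. 354 (2004), 277--289.

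\bibitem[Si]{Si} C. Simpson, {\em Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem[St1]{St1} J.H.M. Steenbrink, {\em Mixed Hodge structure on the vanishing cohomology}, in: Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 525--563.

\bibitem[St2]{St2} J.H.M. Steenbrink, {\em Mixed Hodge structures associated with isolated singularities}, Proc. Sympos. Pure Math. 40, Part 2 (1983), 513--536.

\bibitem[SZ]{SZ} J.H.M. Steenbrink, S. Zucker, {\em Variation of mixed Hodge structure. I}, Invent. Math. 80 (1985), 489--542.

\bibitem[Ta]{Ta} K. Takeuchi, {\em On the topology of fibers of rational functions}, arXiv:2610.20025.

\bibitem[Va]{Va} A.N. Varchenko, {\em On the monodromy operator in vanishing cohomology and the operator of multiplication by $f$ in the local ring}, Soviet Math. Dokl. 24 (1981), 248--252.

\bibitem[Za1]{Za1} M. Zaidenberg, contribution to: R.V. Gurjar et al., {\em Open problems on open algebraic varieties}, arXiv:alg-geom/9506006.

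\bibitem[Za2]{Za2} M. Zaidenberg, {\em Selected problems}, arXiv:math/0501457.

\bibitem[Zu]{Zu} K. Zuo, {\em On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. 4 (2000), 279--301.

\end{thebibliography}

\end{document}
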